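\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\makeatletter
\let\c@equation=\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\U}{U}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Theta series and the virtual Betti numbers of moduli spaces of curves}
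\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

Let $\CM_{g,n}(N)$ be the moduli space of smooth complex curves of genus $g$
with $n$ marked points and a symplectic level $N$ structure, $N\ge3$. It is a
smooth variety of dimension $3g-3+n$, and a classifying space for a subgroup of
finite index in the mapping class group $\Gamma_{g,n}$. In genus one, Getzler
\cite{Getzler} used Eichler--Shimura theory to calculate its Serre
characteristic in terms of modular forms of level $N$. In that case, the first
Betti number already tends to infinity with $N$.

In higher genus, the cohomology of low degree does not see the level. Putman
\cite{Putman} proves that $H^k(\CM_{g,n}(N),\Q)$ is independent of $N$ when $g$
is large compared to $k$. Gaifullin \cite{Gaifullin} proves that the homology
of the Torelli group is finitely generated in degrees at most $g-2$; with
Borel's stability theorem, in the range of \cite{Tshishiku}, this bounds the
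Betti numbers of $\CM_g(N)$ in those degrees. At the other extreme, the Betti
numbers are unbounded in the cohomological dimension \cite{FP,BBP}. If all
subgroups of finite index are allowed, they are also unbounded in the middle
degree $3g-3+n$, by the theorems of McMullen \cite{McMullen}, Harer and Zagier
\cite{HZ}, and L\"uck \cite{Luck}.

This paper is about the degrees between $g-2$ and the middle. Recall that the
$k$th \emph{virtual Betti number} of a group is the supremum of the $k$th Betti
numbers of its subgroups of finite index.

\begin{thmA}
Let $g\ge2$ and $n\ge0$. The $k$th virtual Betti number of $\Gamma_{g,n}$ is
infinite for every $k$ such that $g-1\le k\le3g-3+n$.
\end{thmA}

In most of these degrees, the covers $\CM_{g,n}(N)$ suffice, and there is an
explicit bound. Let $\rho(N)$ be the number of distinct integers $x^2+y^2$ with
$x,y\in\Z$ and $0\le x,y<N/4$. By Landau's theorem on sums of two squares,
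$\rho(N)\ge cN^2/\sqrt{\log N}$ for some $c>0$.

\begin{thmB}
Let $g\ge2$, let $N\ge8$ be divisible by $4$, and let $g\le k<3g-3+n$. If
$n=0$, suppose that $k\ne g+1$ and $k\ne3g-5$. Then the pure Hodge structure
$W_kH^k(\CM_{g,n}(N))$ has a Hodge number
$$
h^{p,q}\ge\rho(N)^g-1 \qquad\text{with } p-q\ge g .
$$
\end{thmB}

Thus each of these Betti numbers grows at least as fast as $N^{2g-o(1)}$,
through classes which are not of Tate type. For example, $\rho(8)=3$; counting
complex conjugates, each of the Betti numbers $b_5,\dots,b_{12}$ of
$\CM_{5,1}(8)$ is at least $484$.

Our classes come from theta series of binary quadratic forms, which in genus
one are Hecke's cusp forms with complex multiplication. It is classical that
such series give holomorphic $g$-forms $\theta$ on Siegel modular varieties
(Weissauer \cite{Weissauer}, Freitag \cite{Freitag}; see Anderson
\cite{Anderson} for unitary groups), and the case $k=g$ is a short step from
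this. The difficulty lies in the higher degrees. We must show that the product
of $\theta$ with a tautological class survives on the \emph{open} moduli space,
where the hard Lefschetz theorem is not available.

We do this by showing that $\theta\lambda_{g-1}$ vanishes on every component of
the boundary, although $\theta$ itself need not, while
$$
\int\theta\,\bar\theta\,\lambda_{g-1}\,\kappa_1^{g-2}\ne0 .
$$
The model is Faber's use of $\lambda_g\lambda_{g-1}$ to detect tautological
classes \cite{Faber}, with $\theta\bar\theta$ in place of $\lambda_g$. Pointwise
positivity of the Chern forms of the Hodge bundle was used in a related way by
Keel and Sadun \cite{KS}. The restriction of automorphic classes to
subvarieties of compact Shimura varieties has been studied by Venkataramana
\cite{Venkataramana}, among others.

We should say what is not proved here. We obtain no classes of level one; in
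particular, we could not decide whether $\Mbar_g$ has a canonical form for large
$g$, which would be the closest analogue of the discriminant form on
$\Mbar_{1,11}$. We also do not know whether $g-1$ is the least degree in which
the virtual Betti number is infinite.

\subsection*{Outline of the paper}
Section 1 introduces the theta forms and describes their degeneration. Section
2 contains two facts about Chern forms. In Section 3, we combine these to prove
Theorem B when $n\ge1$ or $k\equiv g\pmod2$. The remaining cases are treated in
Section 4, by a calculation in the tautological ring. In Section 5, Prym
varieties supply the degrees $g-1$, $g+1$ and $3g-5$, completing the proof of
Theorem A.

Cohomology has complex coefficients from now on, and $N\ge8$ is divisible by
$4$.

\section{Binary theta series as differential forms}

\subsection{Theta forms}
Let $\CA_h(N)$ be the moduli space of principally polarized abelian varieties
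of dimension $h$ and level $N$, and let $\CX^n_h(N)$ be the $n$th fibred power
of its universal family. This is a quotient of $\HH_h\times(\C^h)^n$, where
$\HH_h$ is the Siegel upper half-space, with coordinates
$(\tau,z_1,\dots,z_n)$. For a column vector $\xi\in\C^h$, define
\begin{gather*}
\om_\xi=(d\tau\,\xi)_1\wedge\dots\wedge(d\tau\,\xi)_h , \qquad
\Om_\xi=\om_\xi\wedge\xi^tdz_1\wedge\dots\wedge\xi^tdz_n , \\
e_\xi(\tau)=\exp\bigl(2\pi i\,\bar\xi^t\tau\xi/N\bigr) .
\end{gather*}
Since $\tau$ is symmetric, every vector $v$ satisfies
\begin{equation}\label{kill}
\om_\xi\wedge(\xi^t\,d\tau\,v)=0 .
\end{equation}
It follows that $e_\xi\Om_\xi$ is closed, and that $\Om_\xi$ is unchanged if
$z_j$ is replaced by $z_j+\tau b+b'$, for constant vectors $b$ and $b'$.

For $a\in\Z[i]^h$, let
$$
\theta_a=\sum_{\xi\in a+(N/2)\Z[i]^h}e_\xi(\tau)\,\Om_\xi .
$$
A \emph{theta form} is a linear combination of the $(h+n)$-forms $\theta_a$.

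\begin{proposition}\label{modular}
The space of theta forms is stable under $\Sp(2h,\Z)$, and each theta form
descends to $\CX_h^n(N)$.
\end{proposition}
\begin{proof}
Put $m=h+n$ and $F_a(\tau)=\sum_\xi e_\xi(\tau)\xi^{\otimes m}$, with the same
range of summation. This is a theta series with pluriharmonic coefficients, for
an even binary lattice of level $N$. For
$\gamma=\bigl[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\bigr]\in\Sp(2h,\Z)$,
put $J=C\tau+D$. The classical transformation law \cite{Freitag,KV} states that
$$
F_a(\gamma\tau)=\det(J)\,J^{\otimes m}\sum_bc_{ab}(\gamma)F_b(\tau) ,
$$
where $a$ and $b$ are taken modulo $N/2$, and $c(\gamma)$ is a constant matrix,
equal to the identity if $\gamma\equiv1\pmod N$.

There is a linear map $L$ on symmetric tensors with
$L(\xi^{\otimes m})=\Om_\xi$, and $\theta_a=L(F_a)$. The element $\gamma$ sends
$z_j$ to $J^{-t}z_j$, and
$$
d(\gamma\tau)=J^{-t}\,d\tau\,J^{-1} , \qquad
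d(J^{-t}z_j)=J^{-t}\bigl(dz_j-d\tau\,C^tJ^{-t}z_j\bigr) .
$$
By \eqref{kill}, $\gamma^*\Om_{J\xi}=\det(J)^{-1}\Om_\xi$ at each point. Hence
$\gamma^*\theta_a=\sum_bc_{ab}(\gamma)\theta_b$. Invariance under translation
by periods was noted above.
\end{proof}

\subsection{Degeneration}
Let $X$ be a smooth projective variety, let $U$ be the complement of a divisor
with simple normal crossings, and let $U\to\CX^n_h(N)$ be a morphism. Let $D$
be a component of $X\setminus U$, with local equation $s=0$ near a general
point.

Since $N\ge3$, the abelian scheme on $U$ has semi-abelian reduction along $D$.
Let $r$ be the rank of the toric part. In a suitable symplectic basis, we have
\begin{equation}\label{orbit}
\tau=\tau_0+\frac{\log s}{2\pi i}\,Q , \qquad
Q=\begin{bmatrix}Q_1&0\\0&0\end{bmatrix} ,
\end{equation}
where $\tau_0$ is holomorphic and $Q_1$ is a positive definite integral
$r\times r$ matrix. The lower right block $\tau'\in\HH_{h-r}$ of $\tau_0|_D$ is
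a period matrix of the abelian part \cite{FC,Schmid}.

The component group of the N\'eron model is finite, so a multiple of each of
the $n$ sections extends to the semi-abelian scheme. Thus
$z_j=z_{j,0}+\tau b_j+b_j'$, where $z_{j,0}$ is holomorphic and
$b_j,b'_j\in\Q^h$. We may replace $z_j$ by $z_{j,0}$ in $\Om_\xi$.

\begin{lemma}\label{extend}
The pull-back to $U$ of a theta form $\theta$ extends to a holomorphic form on
$X$. Near a general point of $D$, the form $\theta|_D$ is a convergent sum of
forms, each divisible by $\om_{\xi'}(\tau')$ for some non-zero
$\xi'\in\C^{h-r}$.
\end{lemma}
\begin{proof}
By Proposition \ref{modular}, $\theta$ is still a theta form in the basis of
\eqref{orbit}. Write $\theta=\theta'+\theta''$, where $\theta'$ is the sum of
the terms with $Q\xi=0$.

Put $y=-\log|s|/2\pi$. There are positive constants $c$ and $y_0$ such that
$\im\tau\ge c+(y-y_0)Q$ for small $s$. In the terms of $\theta'$, we may
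replace $\tau$ by $\tau_0$, so $\theta'$ is holomorphic across $D$. In these
terms $\xi=(0,\xi')$, and on $D$ the last $h-r$ factors of $\om_\xi$ form
$\om_{\xi'}(\tau')$.

If $Q\xi\ne0$, then $\bar\xi^tQ\xi\ge1$, and
$$
|e_\xi(\tau)|\le C\,|s|^{1/N}\exp(-2\pi c|\xi|^2/N) .
$$
The form $\Om_\xi$ has at most a logarithmic pole, and is polynomial in $\xi$.
Therefore the coefficients of $\theta''$ in a frame of logarithmic forms are
$O(|s|^{1/N})$. Being single-valued, they are divisible by $s$. It follows that
$\theta''$ is holomorphic and restricts to zero on $D$. Finally, $\theta$
extends in codimension two by Hartogs's theorem.
\end{proof}

\section{The Chern forms of the Hodge bundle}

The Hodge bundle $\E$ on $\HH_h$ has a frame of normalized differentials
$\nu_1,\dots,\nu_h$, in which its metric is a constant multiple of $Y=\im\tau$.
Its curvature is
$$
R=\tfrac14\,d\tau\,Y^{-1}\wedge d\bar\tau\,Y^{-1} .
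$$
Let $c_k=c_k(\tau)$ be the $k$th Chern form, the sum of the principal
$k\times k$ minors of $iR/2\pi$. For $u\in\C^h$ and $1\le j\le h$, put
$$
\mu_{u,j}=\bigwedge_{k\ne j}(d\tau\,u)_k .
$$
The second part of the following lemma is a form of the positivity theorem of
Bott and Chern \cite{BC}.

\begin{lemma}\label{Chern}
\textup{(i)} For all $\xi\in\C^h$, we have $\om_\xi\wedge c_h=0$.

\textup{(ii)} At each point, $c_{h-1}$ is a finite sum
$\sum_\alpha i^{(h-1)^2}\mu_\alpha\wedge\bar\mu_\alpha$, where the covectors
$\mu_\alpha$ have the same span as the $\mu_{u,j}$.
\end{lemma}
\begin{proof}
Modulo the ideal generated by the components of $d\tau\,\xi$, we have
$\xi^tR=0$. The entries of $R$ commute, so $\det R$ lies in this ideal when
$\xi\ne0$. This proves (i).

A real linear change of frame preserves the span of the $\mu_{u,j}$, so for
(ii) we may suppose that $Y=1$ at the point. Then
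$4R_{kl}=\sum_md\tau_{km}\wedge d\bar\tau_{lm}$. Let $u$ be a standard complex
Gaussian vector. By Wick's formula, the expectation of
$$
i^{(h-1)^2}\mu_{u,j}\wedge\bar\mu_{u,j}
=\bigwedge_{k\ne j}i\,(d\tau\,u)_k\wedge\overline{(d\tau\,u)_k}
$$
is $\det(4iR_{kl})_{k,l\ne j}$; the signs in the determinant arise because
one-forms anticommute. Now sum over $j$, and diagonalize the resulting positive
Hermitian tensor.
\end{proof}

To pass from forms to cohomology, we use the following case of a theorem of
Koll\'ar \cite[Theorem 5.20]{Kollar}, which extends a theorem of Mumford
\cite{Mumford}.

\begin{theorem}\label{currents}
Let $X$ be a smooth projective variety, and let $\E$ be the Hodge bundle of a
semi-abelian scheme on $X$ which is a principally polarized abelian scheme
outside a divisor with normal crossings. Then the Chern forms of $\E$ are
integrable on $X$, and define closed currents representing its Chern classes.
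\end{theorem}

\section{Theta forms on $\CM_{g,n}(N)$}

\subsection{The setting}
Let $g\ge2$ and $U=\CM_{g,n}(N)$. Map $U$ to $\CX_g^n(N)$ by sending
$(C,x_1,\dots,x_n)$ to the Jacobian of $C$, with the $n$ points
$(2g-2)x_j-K_C$.

The normalization of the coarse space of $\Mbar_g$ in $\CM_g(N)$ carries a
stable curve \cite{Gabber}. By resolution of singularities, there are smooth
projective compactifications $X_0$ of $\CM_g(N)$ and $X$ of $U$, whose
boundaries have simple normal crossings, with compatible morphisms
$$
X_0\to\Mbar_g , \qquad X\to\Mbar_{g,n} , \qquad X\to X_0 .
$$
We pull back the classes $\lambda_k=c_k(\E)$ and $\kappa_k$ from $\Mbar_g$. By
Lemma \ref{extend}, each theta form defines a holomorphic $(g+n)$-form on $X$.

\begin{proposition}\label{boundary}
Let $\theta$ be a theta form. If $y\in H^\bullet(X)$ restricts to zero on $U$,
then
$$
\int_Xy\,\bar\theta\,\lambda_{g-1}=0 .
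$$
\end{proposition}
\begin{proof}
The class $y$ is a sum of Gysin images of classes on the components $D$ of
$X\setminus U$ \cite[III, 8.2.8]{Deligne}. Since $\lambda_{g-1}$ is real, it
suffices to show that $\theta\lambda_{g-1}$ vanishes in $H^\bullet(D)$.

We may check this on a smooth projective variety $D'$ with a generically finite
map onto $D$. Choose $D'$ so that the stable curve over it is glued along
sections from stable pointed curves $C_v$, all smooth outside a divisor with
normal crossings. Let $\E'$ be the sum of the Hodge bundles of the $C_v$. Taking
residues gives an exact sequence
$$
0\to\E'\to\E\to\CO^r\to0 ,
$$
so that $\lambda_{g-1}=c_{g-1}(\E')$ on $D'$. By Theorem \ref{currents}, it is
enough to show that the form $\theta|_D\wedge c_{g-1}(\tau')$ vanishes near a
general point of $D$. There are four cases.
\begin{enumerate}
\item If $r\ge2$, then $\E'$ has rank less than $g-1$, and $c_{g-1}(\tau')=0$.
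\item If $r=1$, then $c_{g-1}(\tau')$ is the top Chern form of $\E'$, and Lemmas
\ref{extend} and \ref{Chern}(i) apply.
\item Suppose that $r=0$ and that at least two of the $C_v$ have positive genus.
In a suitable basis, $\tau|_D=\diag(\tau_1,\tau_2)$, with blocks of sizes
$g_1,g_2>0$. Then $\om_\xi=\om_{\xi_1}(\tau_1)\wedge\om_{\xi_2}(\tau_2)$, while
$$
c_{g-1}=c_{g_1}(\tau_1)\,c_{g_2-1}(\tau_2)+c_{g_1-1}(\tau_1)\,c_{g_2}(\tau_2) .
$$
Their product vanishes by Lemma \ref{Chern}(i).
\item In the remaining case, the curve has a component of genus $g$, with trees
of rational curves attached. An extremal rational component carries two marked
points $x_j$ and $x_k$, and $\CO(x_j-x_k)$ is trivial on the whole curve. Hence
$z_j$ and $z_k$ differ by a period along $D$, and $\Om_\xi|_D=0$. \qedhere
\end{enumerate}
\end{proof}

\subsection{A non-zero integral}
Choose a set $\mathsf A$ of Gaussian integers $x+iy$, $0\le x,y<N/4$, containing
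exactly one element of each possible norm. Then $\mathsf A$ has $\rho(N)$
elements, each of which is the unique shortest element of its class modulo
$N/2$. Let $\Theta_{g,n}$ be the space of formal linear combinations of the
$\theta_a$ with $a\in\mathsf A^g\setminus\{0\}$. It has dimension $\rho(N)^g-1$.

\begin{proposition}\label{positive}
If $\theta\in\Theta_{g,n}$ is non-zero, then
$$
\int_X\theta\,\bar\theta\,\lambda_{g-1}\,\kappa_1^{g-2}\ne0 .
$$
\end{proposition}
\begin{proof}
Since $\kappa_1$ is ample on $\Mbar_g$, it is represented on $X_0$ by a smooth
semi-positive form $\ell$, positive on a dense open set. By Theorem
\ref{currents} and Lemma \ref{Chern}(ii), the integral is, up to a power of
$i$, the integral over $U$ of the non-negative form
$$
\sum_\alpha i^{(2g-1+n)^2}(\theta\wedge\mu_\alpha)\wedge
\overline{(\theta\wedge\mu_\alpha)}\wedge\ell^{g-2} .
$$
It therefore suffices to find $u$ and $j$ such that the component of
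$\theta\wedge\mu_{u,j}$ of degree $n$ along the fibres of $U\to\CM_g(N)$ does
not vanish identically on Teichm\"uller space.

The cotangent space to $\CM_g(N)$ is $H^0(C,K_C^2)$, and by Rauch's formula,
$d\tau_{jk}$ is a fixed non-zero multiple of $\nu_j\nu_k$. Write
$\nu_\xi=\sum_k\xi_k\nu_k$ and $\theta=\sum_\xi c(\xi)e_\xi\Om_\xi$. Along the
fibres, $\xi^tdz_l=(2g-2)\nu_\xi(x_l)$. Up to a constant, the component in
question is thus $\sum_\xi c(\xi)e_\xi(\tau)P_\xi$, where
$$
P_\xi=\Bigl(\bigwedge_k\nu_\xi\nu_k\wedge\bigwedge_{k\ne j}\nu_u\nu_k\Bigr)
\otimes\nu_\xi^{\otimes n}
\in\Lambda^{2g-1}H^0(K_C^2)\otimes H^0(K_C)^{\otimes n} .
$$

Pinch the $g$ cycles used to normalize the $\nu_k$, so that $C$ tends to an
irreducible rational curve $C_0$ with $g$ nodes. If $q_1,\dots,q_g$ are
smoothing parameters for the nodes, then
$$
e_\xi(\tau)=e_\xi(\tau_0)\prod_kq_k^{|\xi_k|^2/N} ,
$$
where $\tau_0$ is holomorphic. The $\nu_k$ tend to a basis of sections of the
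dualizing sheaf $K_{C_0}$, and $P_\xi$, which is polynomial in $\xi$, tends to
the tensor $P_\xi(C_0)$ given by the same formula.

Set $q_k=t^{w_k}$, where the $w_k$ are positive and linearly independent over
$\Q$. By the choice of $\mathsf A$, the function $\sum_kw_k|\xi_k|^2$ has a
unique minimum on the support of $c$, at some
$a\in\mathsf A^g\setminus\{0\}$. Letting $t\to0$, we see that it suffices to
choose $u$ and $j$ with $P_a(C_0)\ne0$.

Choose $j$ with $a_j\ne0$. Since $K_{C_0}$ is generated by its sections, we may
choose $u$ so that $\nu_u$ and $\nu_a$ have no common zero. Suppose that
$\nu_a\alpha=\nu_u\beta$, where $\alpha\in H^0(K_{C_0})$ and $\beta$ lies in the
span of the $\nu_k$ with $k\ne j$. Then $\beta/\nu_a=\alpha/\nu_u$ is a regular
function on $C_0$, hence constant. As $a_j\ne0$, this forces $\alpha=\beta=0$.
The $2g-1$ quadratic differentials in $P_a(C_0)$ are therefore linearly
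independent.
\end{proof}

\begin{theorem}\label{main}
For $0\le j\le g-2$, the map $\theta\mapsto\theta\kappa_1^j$ embeds
$\Theta_{g,n}$ in the part of
$$
W_{g+n+2j}H^{g+n+2j}(\CM_{g,n}(N))
$$
of Hodge type $(g+n+j,j)$.
\end{theorem}
\begin{proof}
These classes are restrictions of classes of that type on $X$. If
$\theta\kappa_1^j$ vanishes on $U$, then so does $y=\theta\kappa_1^{g-2}$, and
Propositions \ref{boundary} and \ref{positive} show that $\theta=0$.
\end{proof}

\subsection{Adding marked points}\label{adding}
For $m\le n$, the map $\CM_{g,n}(N)\to\CM_{g,m}(N)$ is a fibration whose fibre
is a configuration space, with non-zero Euler characteristic
$\prod_{l=m}^{n-1}(2-2g-l)$. The transfer of Becker and Gottlieb \cite{BG} shows
that it induces an injection in cohomology. The same holds after base change to
any finite \'etale cover.

If $n\ge1$, each $k$ with $g\le k<3g-3+n$ may be written as $g+m+2j$, with
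$0\le m\le n$ and $0\le j\le g-2$. Theorem \ref{main} thus proves Theorem B for
$n\ge1$. It also proves it for $n=0$ and $k\equiv g\pmod2$.

\section{Integration along the universal curve}

The remaining cases of Theorem B have $n=0$ and $k=g+2a-1$, with
$2\le a\le g-3$. Fix such an $a$, and put $b=g-1-a$.

Let $\pi:\CM_{g,1}(N)\to\CM_g(N)$ be the universal curve, and let $K$ be its
relative canonical class. Then $\kappa_l=\pi_*K^{l+1}$, and $\kappa_0=2g-2$. The
class
$$
k_a=K^a-\frac{\kappa_{a-1}K+\kappa_a}{\kappa_0}
+\frac{\kappa_1\kappa_{a-1}}{\kappa_0^2}
$$
satisfies $\pi_*k_a=\pi_*(Kk_a)=0$.

\subsection{Two results on the tautological ring}
The tautological classes of codimension $g-2$ on $\CM_g$ are the multiples of
$\kappa_{g-2}$ (Looijenga \cite{Looijenga}), which is non-zero in cohomology
(Faber \cite{Faber}). The constants of proportionality were conjectured by Faber
and proved in \cite{GP,Givental}; see also \cite{LX}. We need two cases. For
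positive integers $d_1,\dots,d_r$ with sum $g-2$, put
$$
\langle d_1,\dots,d_r\rangle
=\frac{(2g-3+r)!\,(2g-1)!!}{(2g-1)!\,\prod_l(2d_l+1)!!} .
$$
Then, in codimension $g-2$,
\begin{equation}\label{Faber}
\begin{aligned}
\kappa_x\kappa_y&=\bigl(\langle x,y\rangle-1\bigr)\kappa_{g-2} , \\
\kappa_x\kappa_y\kappa_z&=\bigl(\langle x,y,z\rangle-\langle x+y,z\rangle
-\langle x+z,y\rangle-\langle y+z,x\rangle+1\bigr)\kappa_{g-2} .
\end{aligned}
\end{equation}

The second result is due to Buryak, Shadrin and Zvonkine \cite{BSZ}: on
$\CM_{g,2}$, every polynomial of codimension $g-1$ in the $\kappa$ and $\psi$
classes is a linear combination of $\psi_1^{g-1}$ and $\psi_2^{g-1}$.

\begin{lemma}\label{nonzero}
The class $\pi_*(k_ak_b)$ is non-zero.
\end{lemma}
\begin{proof}
Put $p=a-1$ and $q=b-1$, so that $p,q\ge1$ and $p+q=g-3$. We have
$$
\kappa_0^2\,\pi_*(k_ak_b)=\kappa_0^2\,\pi_*(K^ak_b)
=\kappa_0^2\kappa_{g-2}-\kappa_0(\kappa_{p+1}\kappa_q+\kappa_p\kappa_{q+1})
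+\kappa_1\kappa_p\kappa_q .
$$
Let $T=(2g-1)!!/\bigl((2p+3)!!\,(2q+3)!!\bigr)$. Then
\begin{gather*}
\langle p+1,q\rangle+\langle p,q+1\rangle=2gT , \qquad
\langle g-3,1\rangle=\tfrac13(2g-1)(2g-3) , \\
\langle1,p,q\rangle=\tfrac23g(2p+3)(2q+3)T .
\end{gather*}
Substituting in \eqref{Faber} gives
$$
\kappa_0^2\,\pi_*(k_ak_b)=\frac{4g}3\bigl(2g-1+(2pq-3)T\bigr)\kappa_{g-2} .
$$
The coefficient is positive if $pq\ge2$. If $p=q=1$, then $g=5$ and $T=21/5$,
and the coefficient is $32$.
\end{proof}

Let $p_1$ and $p_2$ be the two projections from the fibred square of the
universal curve. Let $K_l=p_l^*K$, and let $\Delta$ be the diagonal.

\begin{lemma}\label{relation}
There is a constant $c\ne0$ such that
$$
p_1^*k_a\cdot p_2^*k_b=c\,\bigl(K_1^{g-1}+K_2^{g-1}-\kappa_{g-2}[\Delta]\bigr) .
$$
\end{lemma}
\begin{proof}
The complement of the diagonal is $\CM_{g,2}(N)$. By \cite{BSZ} and the Gysin
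sequence,
$$
p_1^*k_a\cdot p_2^*k_b=c_1K_1^{g-1}+c_2K_2^{g-1}+\Delta_*y
$$
for some constants $c_1$, $c_2$ and some class $y$. Both $p_{1*}$ and $p_{2*}$
annihilate the left-hand side. Hence $y=-c_2\kappa_{g-2}=-c_1\kappa_{g-2}$, and
$c_1=c_2$. If this constant were zero, restriction to the diagonal would give
$k_ak_b=0$, contrary to Lemma \ref{nonzero}.
\end{proof}

The next result completes the proof of Theorem B.

\begin{theorem}
For $2\le a\le g-3$, the map $\theta\mapsto\pi_*(\theta k_a)$ embeds
$\Theta_{g,1}$ in the part of $W_{g+2a-1}H^{g+2a-1}(\CM_g(N))$ of Hodge type
$(g+a,a-1)$.
\end{theorem}
\begin{proof}
Extend $\pi$ to the morphism $X\to X_0$ of Section 3. The class
$\pi_*(\theta k_a)$ is then defined on $X_0$, and has the stated type. For
reasons of type, $\pi_*\theta=\pi_*\bar\theta=0$ on $X_0$.

Suppose that $\pi_*(\theta k_a)$ vanishes on $\CM_g(N)$. Multiply the relation
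of Lemma \ref{relation} by $p_1^*\theta$, and apply $p_{2*}$. The result is
$$
\kappa_{g-2}\,\theta=\pi^*\pi_*(\theta K^{g-1})
\qquad\text{on }\CM_{g,1}(N) .
$$
Since $\kappa_1^{g-2}$ is a multiple of $\kappa_{g-2}$ on $\CM_g$, there is a
class $e\in H^\bullet(X_0)$ such that $\theta\kappa_1^{g-2}-\pi^*e$ vanishes on
$\CM_{g,1}(N)$. By Proposition \ref{boundary},
$$
\int_X\theta\,\bar\theta\,\lambda_{g-1}\,\kappa_1^{g-2}
=\int_{X_0}e\,(\pi_*\bar\theta)\,\lambda_{g-1}=0 .
$$
Proposition \ref{positive} now gives $\theta=0$.
\end{proof}

\section{Prym varieties}

\subsection{Double covers}
Put $h=g-1$. Let $Y$ be a connected finite \'etale cover of $\CM_g(3)$ over
which the universal curve has an \'etale double cover with connected fibres,
together with a level $N$ structure on the Prym variety. There is then a
morphism $Y\to\CA_h(N)$, along which we pull back theta forms.

\begin{proposition}\label{Prym}
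Suppose that $j=0$ and $g\ge3$, or that $j=1$ and $g\ge4$. Then
$\theta\mapsto\theta\lambda_1^j$ embeds $\Theta_{h,0}$ in $H^{g-1+2j}(Y)$.
\end{proposition}

We first prove a lemma about the universal curve
$\pi:\CM_{h,1}(N)\to\CM_h(N)$.

\begin{lemma}\label{basic}
Every closed holomorphic $h$-form on $\CM_{h,1}(N)$ is pulled back from
$\CM_h(N)$.
\end{lemma}
\begin{proof}
The component of the form of degree one along the fibres is a section $\eta$ of
$\Om^{h-1}\otimes\E$. Its image in the de Rham complex of $R^1\pi_*\C$ is closed,
so $\eta$ is annihilated by the Kodaira--Spencer map. That is, for tangent
vectors $v_1,\dots,v_h\in H^0(C,K_C^2)^\vee$ and $u\in H^0(C,K_C)$,
$$
\sum_k(-1)^k\bigl\langle v_k,\,
u\cdot\eta(v_1,\dots,\widehat{v_k},\dots,v_h)\bigr\rangle=0 .
$$
Let $v_k$ be evaluation at $x_k$, where $x_1,\dots,x_h$ are general points of
$C$. Choose $u$ to vanish at all of these points except $x_1$. We find that
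$\eta(v_2,\dots,v_h)$ vanishes at the general point $x_1$, and so is zero.
Evaluations span the tangent space, so $\eta=0$. Since the fibres of $\pi$ are
compact, the form descends.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Prym}]
Normalize $\Mbar_g$ in $Y$, and consider the preimage of the stratum
$\CM_{1,1}\times\CM_{h,1}$. The normalization is smooth there, and the reduced
preimage is finite and \'etale over the stratum. The mapping class group is
transitive on the connected double covers of a surface. We may therefore choose
a component $D$ of the preimage along which the double cover is trivial over the
component $C'$ of genus $h$.

The Prym variety extends over $D$, where it is the principally polarized
Jacobian of $C'$ \cite{Beauville}. Let $Z$ be a component of a fibre of
$D\to\CM_{1,1}$. The level structure on the Prym variety makes $Z$ a finite
\'etale cover of $\CM_{h,1}(N)$. The class $\theta\lambda_1^j$ is defined on
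$Y\cup D$, and its restriction to $Z$ is pulled back from the class of the same
name on $\CM_h(N)$. The Chern class of the normal bundle of $D$ restricts on $Z$
to a multiple of $K$.

Suppose that $\theta\lambda_1^j$ vanishes on $Y$. It is then a Gysin image from
$D$, so its restriction to $Z$ is divisible by $K$. Taking the trace, we obtain
$$
\pi^*(\theta\lambda_1^j)=Ky\qquad\text{in }H^{h+2j}(\CM_{h,1}(N)) .
$$
Multiplication by $K$ has type $(1,1)$ for Deligne's bigrading, so we may take
$y$ of type $(h+j-1,j-1)$.

If $j=0$, this forces $y=0$. If $j=1$, then $y$ is the class of a holomorphic
$h$-form on a smooth compactification, so $y=\pi^*y_0$ by Lemma \ref{basic}.
Applying $\pi_*$ gives $(2h-2)y_0=0$, and again $y=0$. Thus $\theta\lambda_1^j$
vanishes on $\CM_h(N)$. On this space $\kappa_1=12\lambda_1$, and $j\le h-2$, so
$\theta=0$ by Theorem \ref{main}.
\end{proof}

\subsection{Cyclic covers of degree four}
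Let $g\ge3$, and again put $h=g-1$. We treat the degree $3g-5=3h-2$ using theta
series for the split unitary group $\U(h,h)$ over $\Q(i)$. This group acts on
$$
\mathfrak D=\{Z\in M_h(\C)\mid(Z-Z^*)/2i>0\} .
$$
Let $P$ and $R$ be invertible $h\times h$ matrices. Let $\zeta$ be the first
column of $P$, and let $\xi_1$ and $\xi_2$ be the first two columns of $R$.
Define the $(3h-2)$-form
$$
\om(\xi_1,\xi_2,\zeta)=\det(P)^{-2}\det(R)^{-1}
\bigwedge_{j=1\text{ or }k\le2}(P^t\,dZ\,R)_{jk} .
$$
Changing the other columns does not change this form. It is a homogeneous
polynomial in $(\xi_1,\xi_2,\zeta)$, by Hartogs's theorem if $h\ge3$ and by
inspection if $h=2$.

For a function $\phi$ on $(\Q(i)^h)^3$ which is supported on a lattice and
periodic under a sublattice of finite index, let
$$
\vartheta_\phi=\sum_\xi\phi(\xi)\,e^{2\pi iZ[\xi]}\,\om(\xi_1,\xi_2,\bar\xi_3) ,
\qquad Z[\xi]=\sum_{l=1}^3\xi_l^*Z\xi_l .
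$$
The span of these forms is stable under $\U(h,h)(\Q)$, and each of them is
invariant under a congruence subgroup. To see this, let
$\gamma=\bigl[\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\bigr]$, and put
$J=CZ+D$ and $J'=\bar CZ^t+\bar D$. A polynomial in $\xi_1$, $\xi_2$ and
$\bar\xi_3$ is pluriharmonic. The associated theta series transforms by
$\det(J)^3$, together with the substitution of $J\xi_1$, $J\xi_2$ and
$J'\bar\xi_3$ for these variables \cite{KV,Shimura}. Since
$d(\gamma Z)=J'^{-t}\,dZ\,J^{-1}$, the form $\om$ contributes the factor
$\det(J')^{-2}\det(J)^{-1}$. The product of the two factors is the constant
$\det(\gamma)^2$, which equals $1$ on a congruence subgroup.

Fix a character $\chi$ of order $4$ of the fundamental group of a surface of
genus $g$. The mapping class group is transitive on such characters, so we may
take $\chi$ to be supported on one handle. This shows that the first cohomology
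with coefficients in $\chi$ is a split skew-Hermitian space of dimension $2h$
over $\Q(i)$; compare Looijenga \cite{LPrym}. We obtain a period map from
Teichm\"uller space to $\mathfrak D$, equivariant for a homomorphism from a
subgroup of finite index in $\Gamma_{g,0}$ to an arithmetic subgroup of
$\U(h,h)(\Q)$. Its codifferential is the multiplication map
$$
H^0(K_C\otimes\chi^{-1})\otimes H^0(K_C\otimes\chi)\to H^0(K_C^2) .
$$

\begin{lemma}\label{rank}
The pull-back of $\om(\xi_1,\xi_2,\zeta)$ to Teichm\"uller space is non-zero for
some $\xi_1$, $\xi_2$ and $\zeta$.
\end{lemma}
\begin{proof}
Put $V^\pm=H^0(K_C\otimes\chi^{\pm1})$. We must find $C$, $\chi$,
$w_1,w_2\in V^+$ and $w_3\in V^-$ such that $w_1V^-+w_2V^-+w_3V^+$ has dimension
at least $3g-5$.

Let $C$ be general. A base point of $V^+$ would give $\chi\cong\CO(x-y)$, and
curves with $4(x-y)\sim0$, $x\ne y$, depend on only $2g-1$ moduli. So $V^+$ has
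no base point. If $g\ge4$, we may also suppose that $V^+$ maps $C$ birationally
onto its image. Otherwise, since $C$ is general, the image is a rational normal
curve of degree $g-2$. This forces $g=4$ and $K_C\otimes\chi\cong L^2$, with $L$
one of the two trigonal pencils, and we choose $\chi$ to avoid this.

Let $B$ be a general effective divisor of degree $g-3$. By the general position
theorem, the sections in $V^+$ vanishing on $B$ form a pencil
$\langle w_1,w_2\rangle$ with base locus exactly $B$. By the base-point-free
pencil trick, the kernel of
$\langle w_1,w_2\rangle\otimes V^-\to H^0(K_C^2)$ is $H^0(\chi^{-2}(B))$. This
vanishes, since $\chi^2\ne1$ and $B$ is general. Thus $w_1V^-+w_2V^-$ is a space
of $2g-2$ dimensions of sections vanishing on $B$. If $w_3$ has no zero on $B$,
then $w_3V^+$ surjects onto $H^0(K_C^2|_B)$, which supplies $g-3$ further
dimensions.
\end{proof}

\begin{proposition}\label{unitary}
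For $g\ge3$, the virtual Betti number of $\Gamma_{g,0}$ in degree $3g-5$ is
infinite.
\end{proposition}
\begin{proof}
By Lemma \ref{rank} and Zariski density, there is a $\xi\in(\Z[i]^h)^3$ such
that, on Teichm\"uller space, $\om(\xi_1,\xi_2,\bar\xi_3)$ is non-zero and
$Z[\xi]$ is not constant. Let $\phi_{r,M}$ be the characteristic function of
$r\xi+M(\Z[i]^h)^3$, where $r\ge1$. As $M\to\infty$, the form
$\vartheta_{\phi_{r,M}}$ tends locally uniformly to a non-zero multiple of
$$
e^{2\pi ir^2Z[\xi]}\,\om(\xi_1,\xi_2,\bar\xi_3) .
$$
These limits are linearly independent on Teichm\"uller space. Given $m$, the
forms with $1\le r\le m$ are therefore linearly independent for large $M$. They
descend to a finite \'etale cover $Y$ of $\CM_g(3)$, which we may choose so that
the local monodromies of the period map are unipotent.

Compactify $Y$ by a divisor with simple normal crossings. Near a general point
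of a boundary component $s=0$, we may apply an element of $\U(h,h)(\Q)$ and the
nilpotent orbit theorem \cite{Schmid} to write
$$
Z=Z_0+\frac{\log s}{2\pi i}\,Q ,
$$
where $Z_0$ is holomorphic, $Q\ge0$ is Hermitian, and $(Z-Z^*)/2i$ is bounded
below by a positive constant. The theta series is then bounded, and $dZ$ has a
logarithmic pole. Our $m$ forms thus have at most logarithmic poles. Such forms
are closed, and inject into the cohomology of $Y$
\cite[II, 3.2.13--14]{Deligne}. Hence $b_{3g-5}(Y)\ge m$.
\end{proof}

\subsection{Proof of Theorem A}
The degree $3g-3+n$ is the known case recalled in the introduction. Theorem B
covers all the other degrees, except for $k=g-1$ and, when $n=0$, for $k=g+1$
and $k=3g-5$. By Section \ref{adding}, it is enough to treat these three with
$n=0$.

If $g\ge4$, they are given by Propositions \ref{Prym} and \ref{unitary}. The
same propositions suffice if $g=3$, since then $g+1=3g-5$. If $g=2$, only $k=1$
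remains. In that case, the Prym map to the modular curve $\CA_1(N)$ is dominant,
because its codifferential is the square of a non-zero Prym differential. It is
therefore injective on $H^1$, and $b_1(\CA_1(N))$ is unbounded. \qed

\begin{thebibliography}{99}

\bibitem{Anderson} G. W. Anderson, \emph{Theta functions and holomorphic
differential forms on compact quotients of bounded symmetric domains}, Duke
Math. J. \textbf{50} (1983).

\bibitem{Beauville} A. Beauville, \emph{Prym varieties and the Schottky
problem}, Invent. Math. \textbf{41} (1977).

\bibitem{BG} J. C. Becker and D. H. Gottlieb, \emph{Transfer maps for fibrations
and duality}, Compositio Math. \textbf{33} (1976).

\bibitem{BC} R. Bott and S. S. Chern, \emph{Hermitian vector bundles and the
equidistribution of the zeroes of their holomorphic sections}, Acta Math.
\textbf{114} (1965).

\bibitem{BBP} T. Brendle, N. Broaddus and A. Putman, \emph{The high-dimensional
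cohomology of the moduli space of curves with level structures II: punctures and
boundary}, arXiv:2003.10913.

\bibitem{BSZ} A. Buryak, S. Shadrin and D. Zvonkine, \emph{Top tautological
group of $\CM_{g,n}$}, J. Eur. Math. Soc. \textbf{18} (2016).

\bibitem{Deligne} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math.
IH\'ES \textbf{40} (1971) and \textbf{44} (1974).

\bibitem{Gabber} P. Deligne, \emph{Le lemme de Gabber}, Ast\'erisque
\textbf{127} (1985).

\bibitem{Faber} C. Faber, \emph{A conjectural description of the tautological
ring of the moduli space of curves}, in: Moduli of curves and abelian varieties,
Vieweg, 1999.

\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian
varieties}, Springer, 1990.

\bibitem{Freitag} E. Freitag, \emph{Singular modular forms and theta relations},
Lecture Notes in Math. 1487, Springer, 1991.

\bibitem{FP} N. Fullarton and A. Putman, \emph{The high-dimensional cohomology
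of the moduli space of curves with level structures}, arXiv:1610.03768.

\bibitem{Gaifullin} A. A. Gaifullin, \emph{Finite generation, algebraicity, and
representation stability for homology of Torelli groups}, arXiv:2606.13517.

\bibitem{Getzler} E. Getzler, \emph{Resolving mixed Hodge modules on
configuration spaces}, Duke Math. J. \textbf{96} (1999).

\bibitem{GP} E. Getzler and R. Pandharipande, \emph{Virasoro constraints and the
Chern classes of the Hodge bundle}, Nuclear Phys. B \textbf{530} (1998).

\bibitem{Givental} A. Givental, \emph{Gromov--Witten invariants and quantization
of quadratic Hamiltonians}, Mosc. Math. J. \textbf{1} (2001).

\bibitem{HZ} J. Harer and D. Zagier, \emph{The Euler characteristic of the
moduli space of curves}, Invent. Math. \textbf{85} (1986).

\bibitem{KV} M. Kashiwara and M. Vergne, \emph{On the Segal--Shale--Weil
representations and harmonic polynomials}, Invent. Math. \textbf{44} (1978).

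\bibitem{KS} S. Keel and L. Sadun, \emph{Oort's conjecture for $A_g\otimes\C$},
J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Kollar} J. Koll\'ar, \emph{Subadditivity of the Kodaira dimension:
fibers of general type}, in: Algebraic geometry, Sendai 1985, Adv. Stud. Pure
Math. 10, 1987.

\bibitem{LX} K. Liu and H. Xu, \emph{A proof of the Faber intersection number
conjecture}, J. Differential Geom. \textbf{83} (2009).

\bibitem{Looijenga} E. Looijenga, \emph{On the tautological ring of $\CM_g$},
Invent. Math. \textbf{121} (1995).

\bibitem{LPrym} E. Looijenga, \emph{Prym representations of mapping class
groups}, Geom. Dedicata \textbf{64} (1997).

\bibitem{Luck} W. L\"uck, \emph{Approximating $L^2$-invariants by their
finite-dimensional analogues}, Geom. Funct. Anal. \textbf{4} (1994).

\bibitem{McMullen} C. T. McMullen, \emph{The moduli space of Riemann surfaces is
K\"ahler hyperbolic}, Ann. of Math. \textbf{151} (2000).

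\bibitem{Mumford} D. Mumford, \emph{Hirzebruch's proportionality theorem in the
non-compact case}, Invent. Math. \textbf{42} (1977).

\bibitem{Putman} A. Putman, \emph{The stable cohomology of the moduli space of
curves with level structures}, arXiv:2209.06183.

\bibitem{Schmid} W. Schmid, \emph{Variation of Hodge structure: the
singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem{Shimura} G. Shimura, \emph{Euler products and Eisenstein series}, CBMS
Regional Conference Series 93, Amer. Math. Soc., 1997.

\bibitem{Tshishiku} B. Tshishiku, \emph{Borel's stable range for the cohomology
of arithmetic groups}, J. Lie Theory \textbf{29} (2019).

\bibitem{Venkataramana} T. N. Venkataramana, \emph{Cohomology of compact locally
symmetric spaces}, Compositio Math. \textbf{125} (2001).

\bibitem{Weissauer} R. Weissauer, \emph{Vektorwertige Siegelsche Modulformen
kleinen Gewichtes}, J. Reine Angew. Math. \textbf{343} (1983).

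\end{thebibliography}

\end{document}
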